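# The Waist of a Manifold with Curvature Bounded Below via Constrained Resampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov's waist theorem says that every continuous map from $S^n$ to $\mathbb R^k$ has a fibre whose neighbourhoods are at least as large as those of the equator $S^{n-k}$. He conjectured that, with normalized volumes, the same bound holds on every closed manifold with sectional curvature at least $1$. We prove this for all $1\le k<n$. One fibre serves for all radii, the target can be any metric space of dimension at most $k$, and only the $(n-k)$-th Ricci curvature needs a lower bound. We also treat curvature bounds of any sign. The proof uses a parabolic comparison, which shares a tangential and normal splitting with the constrained bootstrap of Portier and Delyon, and combines it with Morse theory. It uses neither convex partitions nor minimal varieties.

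## 1 Introduction

Let $X$ be a closed connected Riemannian manifold of dimension $n$, and let $\mu$ be its volume divided by its total volume. For a nonempty closed set $Z\subset X$, put $Z+\varepsilon=\{y:\operatorname{dist}(y,Z)\le\varepsilon\}$. Throughout the paper,
$$1\le k<n,\qquad d=n-k.$$
We ask whether every continuous map $f:X\to\mathbb R^k$ has a fibre $Z=f^{-1}(z)$ such that
$$\mu(Z+\varepsilon)\ \ge\ \frac{\operatorname{vol}(S^{d}+\varepsilon)}{\operatorname{vol}(S^n)}\qquad\text{for all }\varepsilon>0. \tag{1}$$

For the unit sphere this is a theorem of Gromov [10], of which Memarian [16] gave a detailed proof. Karasev and Volovikov [12] extended it to maps into $k$-manifolds, and Klartag [13] proved related inequalities for convex bodies. Gromov conjectured that (1) holds whenever $X$ has sectional curvature at least $1$; see [10] and the account in [17]. The case $k=1$ follows from the Lévy–Gromov isoperimetric inequality. For $k\ge2$, partial answers come from min–max theory [1, 9, 17]. To our knowledge, which may miss very recent work, the conjecture has remained open.

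We prove it under a weaker assumption. For $\kappa\in\mathbb R$, we require
$$\sum_{i=1}^d\sec(e_0,e_i)\ \ge\ d\kappa\qquad\text{for all orthonormal }e_0,e_1,\dots,e_d. \tag{2}$$
This is a lower bound on the $d$-th Ricci curvature. It follows from $\sec\ge\kappa$. By averaging it implies $\operatorname{Ric}\ge(n-1)\kappa$, and for $k=1$ the two are equivalent.

Inequality (1) compares the law of a minimum distance statistic, $\operatorname{dist}(y,Z)$ with $y\sim\mu$, to a reference law. Portier and Delyon [19] study such statistics in order to test whether a parameter lies on a submanifold of codimension $k$. Their constrained bootstrap adds noise to a point of the submanifold and minimizes the distance again. By their Lemma 1, the minimizer follows the tangential part of the noise to first order, so that only $k$ directions contribute to the statistic.

We use a similar splitting in a two-point comparison of diffusions. A fibre of a continuous map has no tangent space, so the splitting is carried out for all $d$-planes at once. The outcome is a parabolic inequality which rules out cohomology in degrees $d$ and above. None of the theorems of [19] is needed. The paper covers in turn:

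- constrained resampling for the distance to a closed set;
- the waist inequality;
- its application to manifolds of positive curvature.

The longer proofs are in the Appendix.

## 2 Constrained resampling for the distance to a closed set

This section concerns a single closed set, and the map $f$ plays no role in it. Assumption (2) is in force from now on.

### 2.1 The reference law

Let $\operatorname{sn}$ solve $\operatorname{sn}''+\kappa\operatorname{sn}=0$ with $\operatorname{sn}(0)=0$ and $\operatorname{sn}'(0)=1$, and let $\operatorname{cs}=\operatorname{sn}'$. Put $D=\operatorname{diam}X$. The Bonnet–Myers theorem gives $\kappa D^2\le\pi^2$. Define
$$w=\operatorname{sn}^{k-1}\,(\operatorname{cs}_+)^{d},\qquad v(\varepsilon)=\frac{\int_0^{\min(\varepsilon,D)}w}{\int_0^Dw}, \tag{3}$$
where $a_+=\max(a,0)$.

**Definition 1.** A nonempty closed set $Z\subset X$ is *wide* if $\mu(Z+\varepsilon)\ge v(\varepsilon)$ for every $\varepsilon>0$.

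On $S^n$, the distance to $S^d$ has density proportional to $\sin^{k-1}r\cos^dr$ on $[0,\pi/2]$. Hence, when $\kappa=1$, every wide set satisfies (1).

### 2.2 Earlier approaches

Three methods are related to our problem.

(i) *Convex partitions.* The proofs in [10, 12, 16] cut the sphere into thin convex pieces. A theorem of Borsuk–Ulam type then places the centres of all the pieces in one fibre. The cuts are totally geodesic hypersurfaces, which a general manifold does not contain.

(ii) *Isoperimetry and needles.* The Lévy–Gromov inequality and Klartag's needle decomposition [14] need only a Ricci bound. They settle the case $k=1$. Example 2 below shows that a Ricci bound is not sufficient for our theorem when $k=2$.

(iii) *Minimal varieties.* Heintze and Karcher [11] compared tubes around a minimal submanifold with the density $w$, and Chahine [6] gave versions under intermediate Ricci bounds. Together with Almgren's theory [1], such estimates bound the $d$-volume of some fibre of a sufficiently regular map [9, 17]. The minimal variety is not itself a fibre, so this does not control the neighbourhood of a fibre at a fixed radius.

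### 2.3 The procedure

In this subsection $\kappa$ and $D$ are any numbers for which (2) holds and
$$\operatorname{diam}X<D,\qquad\kappa D^2<\pi^2. \tag{4}$$
This can be arranged by an arbitrarily small change of the values in Section 2.1.

On a curved space, the perturbed point and its foot point should move by different amounts. Their ratio is a function $\lambda$ of the distance between them. We call $\lambda:[0,D]\to(0,\infty)$ *admissible* if it is smooth, equal to $1$ near $0$, and constant near $D$. Put
$$\beta=\frac{(1+\lambda^2)\operatorname{cs}-2\lambda}{\lambda^2\operatorname{sn}},\qquad b=(k-1)\frac{\operatorname{cs}}{\operatorname{sn}}+d\beta,\qquad w_\lambda(r)=\operatorname{sn}(r)^{k-1}e^{\,d\int_0^r\beta}.$$
Then $w_\lambda'/w_\lambda=b$, and we define
$$\mathcal L\Theta=\frac{(w_\lambda\lambda^2\Theta_r)_r}{w_\lambda}=\lambda^2(\Theta_{rr}+b\,\Theta_r)+(\lambda^2)'\Theta_r. \tag{5}$$

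**Lemma 1.**

*(a) The function $w$ is a uniform limit on $[0,D]$ of functions $w_\lambda$ with $\lambda$ admissible.*

*(b) Let $\lambda$ be admissible. Let $\chi$ be smooth, nonincreasing and nonconstant on $[0,D]$, and constant near each endpoint. Then $\partial_t\bar\Theta=\mathcal L\bar\Theta$ has a solution on $[0,D]\times[0,\infty)$ which is smooth in $(r^2,t)$ and has $\bar\Theta(\cdot,0)=\chi$. It satisfies $\bar\Theta_r<0$ for $0<r<D$ and $t>0$. As $t\to\infty$, it converges uniformly to*
$$\bar\chi=\int_0^D\chi\, w_\lambda\Big/\int_0^Dw_\lambda .$$

The procedure compares this one-dimensional diffusion with a diffusion on $X$.

> **The constrained resampling procedure**
>
> Choose $\lambda$ and $\chi$ as in Lemma 1, numbers $t_0,\sigma>0$, and a smooth function $u_0$ on $X$.
>
> *Reference profile.* Put $\Theta(r,t)=\bar\Theta(r,t_0+t)-\sigma t$. Define $\alpha$ by
> $$\alpha(\Theta(r,t),t)=\lambda(r)^2,\qquad 0\le r\le D,$$
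> and extend $\alpha(\cdot,t)$ to $\mathbb R$ by its two end values.
>
> *Resampling.* Solve
> $$\partial_tu=\operatorname{div}\big(\alpha(u,t)\nabla u\big),\qquad u(\cdot,0)=u_0. \tag{6}$$
>
> *Comparison.* Compute
> $$\psi(x,t)=\max_{y\in X}\big\{\Theta(\operatorname{dist}(x,y),t)-u(y,t)\big\}. \tag{7}$$

The function $\alpha$ is smooth, because $\Theta_r<0$ on $(0,D)$ and $\lambda$ is constant near both endpoints. It also lies between two positive constants. Hence (6) has a global smooth solution, by fact (F1) of the Appendix. The mean $\int u\,\mathrm d\mu$ does not depend on $t$.

For a $d$-plane $P\subset T_xX$, we write $\Delta_P$ for the trace over $P$ of the Hessian in $x$. The letter $P$ also denotes the orthogonal projector onto the plane. The next lemma is our counterpart of the tangential and normal decomposition in [19].

**Lemma 2.** *Let $T>0$. The function $\psi$ is Lipschitz on $X\times[0,T+1]$ and semiconvex in local coordinates. There are constants $K,C>0$ such that, at every interior point where $\psi$ has a second order Taylor expansion,*
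$$\partial_t\psi\ \le\ \Delta_P\psi+K|P\nabla\psi|^2+C|\psi|\qquad\text{for every }d\text{-plane }P. \tag{8}$$

The proof couples variations at two points, as is done for moduli of continuity in [4]. The last two terms of (8) can be removed by a change of function, which leads to the following notion.

**Definition 2.** A *barrier* is a smooth function $\phi$ on a neighbourhood of $X\times[0,T]$ in $X\times\mathbb R$, for some $T>0$, such that $\phi(\cdot,T)>0$ and
$$\partial_t\phi<\Delta_P\phi\qquad\text{on }X\times[0,T],\text{ for every }d\text{-plane }P. \tag{9}$$
Its *trap* is the compact set $\{(x,t)\in X\times[0,T]:\phi(x,t)\le0\}$.

**Proposition 3.** *If a nonempty closed set $Z$ is not wide, then there is a barrier $\phi$ with $\phi(\cdot,0)<0$ on $Z$.*

**Remark 1.** Functions satisfying (9) are barriers for the mean curvature flow of $d$-dimensional sets, as studied by Ambrosio and Soner [2] and Soner and Touzi [21]. In that language, Proposition 3 says that a set which is not wide disappears in finite time. Composing a one-dimensional profile with a distance function is also a familiar idea there [7]. We use no result about this flow.

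## 3 The waist inequality

All cohomology is Čech cohomology with coefficients in $\mathbb Z/2$, and $\dim$ means covering dimension.

### 3.1 The cohomology of traps

Andreotti and Frankel [3] bounded homological dimension by counting the positive eigenvalues of a Hessian. Sha [20] and Wu [24] applied this method to $d$-convexity, and White [23] obtained related restrictions for hypersurfaces moving by mean curvature. We need the following parabolic version.

**Lemma 4.** *If $A$ is the intersection of a finite nonempty family of traps, then $\check H^j(A)=0$ for all $j\ge d$.*

### 3.2 Existence of a wide fibre

It costs nothing to allow general families of subsets of $X$.

**Theorem 5.** *Assume (2). Let $W$ and $Y$ be compact metric spaces, and let $g:W\to X$ and $f:W\to Y$ be continuous, with $f$ onto. Suppose that $g^*:\check H^j(X)\to\check H^j(W)$ is nonzero for some $j\ge d+\dim Y$. Then $g(f^{-1}(z))$ is wide for some $z\in Y$.*

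Our main result is a special case.

**Theorem 6.** *Assume (2). Let $f$ be a continuous map from $X$ to a metric space of dimension at most $k$. Then there is $z\in f(X)$ such that*
$$\mu\big(f^{-1}(z)+\varepsilon\big)\ \ge\ \frac{\int_0^{\varepsilon}\operatorname{sn}^{k-1}(\operatorname{cs}_+)^{n-k}}{\int_0^{\operatorname{diam}X}\operatorname{sn}^{k-1}(\operatorname{cs}_+)^{n-k}}\qquad\text{for all }0<\varepsilon\le\operatorname{diam}X.$$

*Proof.* Apply Theorem 5 with $W=X$, $g$ the identity, $Y=f(X)$ and $j=n$. We have $\dim Y\le k$ and $\check H^n(X)=\mathbb Z/2$. ∎

## 4 Application to manifolds of positive curvature

Taking $\kappa=1$ in Theorem 6 and using the observation after Definition 1 gives Gromov's conjecture.

**Corollary 7.** *Let $X$ be a closed connected $n$-manifold with $\sec\ge1$, or more generally satisfying (2) with $\kappa=1$. Let $1\le k<n$. Every continuous map from $X$ to $\mathbb R^k$, or to any metric space of dimension at most $k$, has a fibre $Z$ satisfying (1).*

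Letting $\varepsilon\to0$, the same fibre has lower Minkowski content
$$\liminf_{\varepsilon\to0}\frac{\operatorname{vol}(Z+\varepsilon)}{\omega_k\varepsilon^k}\ \ge\ \frac{\operatorname{vol}(X)}{\operatorname{vol}(S^n)}\operatorname{vol}(S^d),$$
where $\omega_k$ is the volume of the unit ball of $\mathbb R^k$. This is the constant given by approach (iii), obtained here for maps that are only continuous.

**Example 1.** The bound is attained by linear projections $S^n\to\mathbb R^k$. It is also attained on manifolds of arbitrarily small volume. Consider the Hopf map $S^{2m+1}/\mathbb Z_q\to\mathbb{CP}^m$, where $\mathbb Z_q$ acts by scalar multiplication. Each fibre lifts to one great circle. Hence (1) is an equality for every fibre and every $\varepsilon$.

**Example 2.** In Corollary 7, assumption (2) cannot be replaced by $\operatorname{Ric}\ge n-1$. Let $X$ be the product of two 2-spheres of radius $1/\sqrt3$, so that $n=4$ and $\operatorname{Ric}=3$. Let $f$ be the projection onto one factor. As $\varepsilon\to0$, every fibre satisfies
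$$\mu(Z+\varepsilon)=\tfrac12\big(1-\cos(\sqrt3\,\varepsilon)\big)\sim\tfrac34\varepsilon^2,$$
while the right side of (1) is $1-\cos^3\varepsilon\sim\frac32\varepsilon^2$.

**Remark 2.** For $\kappa=0$, Theorem 6 gives a fibre with $\mu(Z+\varepsilon)\ge(\varepsilon/\operatorname{diam}X)^k$ for all $\varepsilon\le\operatorname{diam}X$. This bound does not involve $n$. Taking $Y$ to be a point in Theorem 5 shows that a closed set $Z$ is wide whenever the restriction $\check H^j(X)\to\check H^j(Z)$ is nonzero for some $j\ge d$.

## 5 Concluding remarks

The method has three useful features.

1. Curvature enters only through the second variation of length, and no symmetry of $X$ is needed.
2. The class of barriers does not depend on $\varepsilon$. This is why one fibre serves for all radii.
3. The target enters only through its dimension.

We have not treated the case $k=n$, which on the sphere is the Borsuk–Ulam theorem. Nor have we classified the cases of equality. An extension to Alexandrov spaces would need a substitute for the smoothing and the Morse theory used below.

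## Appendix

We use the following standard facts.

**(F1)** If $\alpha$ is smooth and lies between two positive constants, then (6) has a global smooth solution on a closed manifold for every smooth $u_0$. See [15, Ch. V] and [22, Ch. 15].

**(F2)** A semiconvex function has a second order Taylor expansion almost everywhere (Alexandrov's theorem).

**(F3)** Morse functions are dense in the strong $C^2$ topology. If a manifold carries a proper Morse function, bounded below, whose indices are all less than $d$, then it has the homotopy type of a complex of dimension less than $d$ [18].

**(F4)** The cohomology of a decreasing intersection of compact sets is the direct limit of their cohomologies. The cohomology of a compact subset of a manifold is the direct limit of the cohomologies of its neighbourhoods [5, Ch. II].

**(F5)** Let $A\to Y$ be a continuous map of compact metric spaces whose fibres have no cohomology in degrees $\ge d$. Then $\check H^j(A)=0$ for $j\ge d+\dim Y$. Indeed, in the Leray spectral sequence [5, Ch. IV], the term $E_2^{pq}$ vanishes if $q\ge d$ or $p>\dim Y$.

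### Proof of Lemma 1

(a) Where $\operatorname{cs}>0$, the identity $\operatorname{cs}^2+\kappa\operatorname{sn}^2=1$ gives
$$\beta=\frac{\operatorname{cs}'}{\operatorname{cs}}+\frac{\operatorname{cs}}{\operatorname{sn}}\Big(\frac1\lambda-\frac1{\operatorname{cs}}\Big)^2. \tag{10}$$
First take the Lipschitz function $\lambda_\delta=\max(\operatorname{cs},\delta)$, with $0<\delta<1$. The set $\{\operatorname{cs}\ge\delta\}$ is an interval starting at $0$, and on it $w_{\lambda_\delta}=w$ by (10). Beyond this interval, the numerator of $\beta$ is at most $(1+\delta^2)\delta-2\delta<0$. There both $w_{\lambda_\delta}$ and $w$ lie between $0$ and $\delta^d\operatorname{sn}^{k-1}$. Thus $w_{\lambda_\delta}\to w$ uniformly as $\delta\to0$.

Next fix $\delta$, and approximate $\lambda_\delta$ uniformly by admissible functions with a common Lipschitz constant. The corresponding functions $\beta$ converge pointwise on $(0,D]$. They are uniformly bounded: near $0$ this follows from (10) and $|\lambda-\operatorname{cs}|=O(r)$. By dominated convergence, the corresponding weights converge uniformly to $w_{\lambda_\delta}$.

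(b) Near $0$ we have $\beta=2(\operatorname{cs}-1)/\operatorname{sn}$, which is smooth and odd. So $m=w_\lambda/r^{k-1}$ is a smooth positive radial function on the closed ball of radius $D$ in $\mathbb R^k$. On radial functions, $\mathcal L=m^{-1}\operatorname{div}(m\lambda^2\nabla\,\cdot\,)$.

Solve the linear, uniformly parabolic Neumann problem for this operator with initial value $\chi(|\cdot|)$. All compatibility conditions hold, since $\chi$ is constant near $D$. The solution is radial and smooth up to $t=0$, hence smooth in $(r^2,t)$. By the eigenfunction expansion, it converges uniformly to its weighted mean $\bar\chi$.

The flux $F=w_\lambda\lambda^2\bar\Theta_r$ satisfies $F_t=\lambda^2(F_{rr}-bF_r)$ on $(0,D)$ and vanishes at both endpoints. At $t=0$ it is nonpositive and not identically zero. The weak and strong maximum principles give $F<0$ for $0<r<D$ and $t>0$. ∎

### Proof of Lemma 2

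In local coordinates, the functions $\operatorname{dist}(\cdot,y)^2$ are Lipschitz and semiconcave, uniformly in $y$. The function $\Theta$ is smooth in $(r^2,t)$ and nonincreasing in $r^2$. So the functions of $(x,t)$ maximized in (7) are uniformly Lipschitz and uniformly semiconvex, and $\psi$ inherits both properties.

Fix a point $(x,t)$ as in the statement and a $d$-plane $P$. Let $y$ attain the maximum in (7), and put $r=\operatorname{dist}(x,y)<D$. Below, $\psi$ is evaluated at $(x,t)$, $u$ at $(y,t)$, and functions of the distance at $r$.

*Step 1: the time derivative.* Keeping $x$ and $y$ fixed and varying $t$ gives
$$\partial_t\psi=\mathcal L\Theta-\sigma-\partial_tu. \tag{11}$$

*Step 2: one pair of variations.* Suppose that $r>0$. Let $\gamma:[0,r]\to X$ be a unit speed minimizing geodesic from $x$ to $y$. Identify the tangent spaces along $\gamma$ by parallel transport, and put $e_0=\gamma'$. For $\xi=\xi_0e_0+\xi^\perp\in T_xX$ and $\zeta=\zeta_0e_0+\zeta^\perp\in T_yX$, define
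$$V(\tau)=\frac{\operatorname{sn}(r-\tau)}{\operatorname{sn}(r)}\,\xi^\perp+\frac{\operatorname{sn}(\tau)}{\operatorname{sn}(r)}\,\zeta^\perp.$$
Let $\ell(\theta)$ be the length of the curve
$$\tau\mapsto\exp_{\gamma(\tau)}\Big(\theta\Big[V(\tau)+\big((1-\tfrac\tau r)\xi_0+\tfrac\tau r\zeta_0\big)e_0\Big]\Big).$$
Its endpoints move along geodesics as $\theta$ varies. Since $V''+\kappa V=0$, the first and second variation formulas give
$$\ell'(0)=\zeta_0-\xi_0,\qquad
\ell''(0)=\frac{(|\xi^\perp|^2+|\zeta^\perp|^2)\operatorname{cs}-2\langle\xi^\perp,\zeta^\perp\rangle}{\operatorname{sn}}-\int_0^r\mathcal R(V)\,\mathrm d\tau, \tag{12}$$
where $\mathcal R(V)=(\sec(e_0,V)-\kappa)|V|^2$.

The distance between the endpoints is at most $\ell(\theta)$, and $\Theta$ is nonincreasing. By (7), for small $\theta$,
$$\psi(\exp_x\theta\xi,t)+u(\exp_y\theta\zeta,t)\ \ge\ \Theta(\ell(\theta),t),$$
with equality at $\theta=0$. This holds whether or not $y$ is a cut point of $x$. The first order terms give $\nabla\psi=-\Theta_re_0$ and $\nabla u=\Theta_re_0$. The second order terms give
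$$\nabla^2\psi(\xi,\xi)+\nabla^2u(\zeta,\zeta)\ \ge\ \Theta_{rr}\,\ell'(0)^2+\Theta_r\,\ell''(0). \tag{13}$$

*Step 3: the point $x$ follows the part of the perturbation that lies in $P$.* Since $d\le n-1$, we can complete $e_0$ to an orthonormal basis $e_0,\dots,e_{n-1}$ such that
$$P=\operatorname{span}(e_1,\dots,e_{d-1},\,c\,e_d+s\,e_0),\qquad c^2+s^2=1.$$
In particular $|P\nabla\psi|^2=s^2\Theta_r^2$. Define a second orthonormal basis by $E_d=c\,e_d+s\,e_0$, $E_0=c\,e_0-s\,e_d$, and $E_i=e_i$ otherwise. We sum (13) over the $n$ pairs
$$(\xi,\zeta)=(E_i,\lambda E_i)\ \text{ for }1\le i\le d,\qquad(\xi,\zeta)=(0,\lambda E_i)\ \text{ for the other }k\text{ indices}.$$
The left sides add up to $\Delta_P\psi+\lambda^2\Delta u$. The numbers $\ell'(0)^2$ add up to
$$s^2(\lambda-1)^2+c^2\lambda^2=\lambda^2+s^2(1-2\lambda).$$
The fractions in (12) add up to
$$(d-s^2)\lambda^2\beta+(k-1+s^2)\lambda^2\frac{\operatorname{cs}}{\operatorname{sn}}=\lambda^2b+s^2\,\frac{2\lambda-\operatorname{cs}}{\operatorname{sn}}.$$

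For the curvature terms, put $p=\operatorname{sn}(r-\tau)/\operatorname{sn}(r)$ and $q=\lambda\operatorname{sn}(\tau)/\operatorname{sn}(r)$. By (4), both are nonnegative and uniform bounds hold for them. We have
$$\sum\mathcal R(V)=q^2\sum_{i=1}^{n-1}\mathcal R(e_i)+(p^2+2pq)\Big(\sum_{i=1}^d\mathcal R(e_i)-s^2\mathcal R(e_d)\Big).$$
Both sums over $i$ are nonnegative by (2). Therefore $\int_0^r\sum\mathcal R(V)\ge-C_1s^2$, where $C_1$ does not depend on $x$, $y$ or $P$. As $\Theta_r\le0$, we obtain
$$\Delta_P\psi+\lambda^2\Delta u\ \ge\ \lambda^2(\Theta_{rr}+b\,\Theta_r)+s^2\mathcal E, \tag{14}$$
where
$$\mathcal E=(1-2\lambda)\Theta_{rr}+\frac{2\lambda-\operatorname{cs}}{\operatorname{sn}}\,\Theta_r+C_1\Theta_r .$$

Near $r=0$ we have $\lambda=1$, so $\mathcal E=-\Theta_{rr}+\Theta_r/r+O(r)$. This tends to $0$ with $r$, uniformly for $t\in[0,T+1]$. Choose $r_1>0$ such that $\mathcal E\ge-\sigma$ for $r\le r_1$. On $[r_1,\operatorname{diam}X]\times[0,T+1]$, the function $\mathcal E$ is bounded and $\Theta_r^2$ is bounded away from zero. Hence, for some $K>0$,
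$$s^2\mathcal E\ \ge\ -\sigma-Ks^2\Theta_r^2=-\sigma-K|P\nabla\psi|^2. \tag{15}$$

*Step 4: the equation for $u$.* We know that $u=\Theta-\psi$ and $|\nabla u|^2=\Theta_r^2$. By definition, $\alpha(\Theta,t)=\lambda^2$ and $\alpha_u(\Theta,t)\Theta_r=(\lambda^2)'$. The derivatives of $\alpha$ and $u$ are bounded for $t\le T+1$. It follows that
$$\partial_tu=\alpha(u,t)\Delta u+\alpha_u(u,t)|\nabla u|^2\ \ge\ \lambda^2\Delta u+(\lambda^2)'\Theta_r-C|\psi|. \tag{16}$$
Combining (5), (11) and (16) gives
$$\partial_t\psi\ \le\ \lambda^2(\Theta_{rr}+b\,\Theta_r-\Delta u)-\sigma+C|\psi|.$$
Now (8) follows from (14) and (15).

*Step 5: the case $r=0$.* Here $y=x$, $\lambda=1$ and $\nabla u=0$. Since
$$\operatorname{dist}(\exp_x\theta\xi,\exp_x\theta\zeta)^2=\theta^2|\xi-\zeta|^2+o(\theta^2),$$
inequality (13) holds with right side $\Theta_{rr}(0,t)|\xi-\zeta|^2$. Sum it over the pairs $(\xi,\xi)$ for an orthonormal basis of $P$, and the pairs $(0,\zeta)$ for an orthonormal basis of $P^\perp$. This gives
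$$\Delta_P\psi+\Delta u\ \ge\ k\,\Theta_{rr}(0,t)=\mathcal L\Theta(0,t).$$
Together with (11) and (16), this proves (8). ∎

### Proof of Proposition 3

*Step 1: choice of the data.* There is $\varepsilon>0$ with $\mu(Z+\varepsilon)<v(\varepsilon)$, and necessarily $\varepsilon<\operatorname{diam}X$. The ratio in (3) is continuous in $(\kappa,D)$. So we can decrease $\kappa$ slightly, and then increase $D$ slightly, to obtain (4) while keeping this strict inequality. Assumption (2) remains true.

By Lemma 1(a), there are an admissible $\lambda$ and a function $\chi$ as in Lemma 1(b) such that $0\le\chi\le\mathbf 1_{[0,\varepsilon]}$ and $\bar\chi>\mu(Z+\varepsilon)$. With $\rho=\operatorname{dist}(\cdot,Z)$, this gives $\int\chi(\rho)\,\mathrm d\mu<\bar\chi$. By continuity, there are $t_0>0$ and a smooth function $u_0$ such that
$$u_0>\bar\Theta(\rho,t_0)\ \text{ on }X,\qquad\int u_0\,\mathrm d\mu<\bar\chi.$$
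By Lemma 1(b), we can take $T$ large, and then $\sigma$ small, so that $\min_r\Theta(r,T)>\int u_0\,\mathrm d\mu$.

Run the procedure with these data. If $x\in Z$, then $\operatorname{dist}(x,y)\ge\rho(y)$ for all $y$, and so $\psi(x,0)<0$. At time $T$, take in (7) a point $y$ that minimizes $u(\cdot,T)$. Since the mean of $u$ is conserved,
$$\psi(x,T)\ \ge\ \min_r\Theta(r,T)-\int u_0\,\mathrm d\mu\ >\ 0\qquad\text{for all }x\in X.$$

*Step 2: removing the lower order terms.* On $X\times[0,T+1]$, put
$$\Phi=e^{-Mt}\big(e^{K\psi}-1\big)_+,\qquad M=Ce^{K\max\psi}.$$
This function is Lipschitz and semiconvex. It vanishes on $Z\times\{0\}$, and $a=\min\Phi(\cdot,T)$ is positive. We claim that, at every interior point where $\Phi$ has a second order expansion,
$$\partial_t\Phi\le\Delta_P\Phi\qquad\text{for every }d\text{-plane }P. \tag{17}$$
If $\Phi=0$ at the point, the point is a minimum, and (17) is clear. Otherwise $\psi>0$ there, and $\psi$ also has a second order expansion. By (8) and the inequality $e^{K\psi}-1\ge K\psi$,
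$$e^{Mt}(\partial_t\Phi-\Delta_P\Phi)\ \le\ KC\psi\, e^{K\psi}-MK\psi\ \le\ 0 .$$

*Step 3: smoothing.* We use the Riemannian convolution of Greene and Wu [8]. Let $\nu$ be a probability measure on $\mathbb R^n\times(1,2)$ with a smooth compactly supported density that is radial in the first variable. For small $h>0$, put
$$\Phi_h(x,t)=\int_{T_xX\times\mathbb R}\Phi(\exp_xh\xi,\ t+h\tau)\,\mathrm d\nu(\xi,\tau).$$
This function is smooth on a neighbourhood of $X\times[0,T]$. It converges to $\Phi$ uniformly on $X\times[0,T]$ as $h\to0$. Every $o(1)$ below refers to $h\to0$ and is uniform in all other variables.

Fix $(x,t)$, a $d$-plane $P$ and an orthonormal basis $E_1,\dots,E_d$ of $P$. Let $\gamma_i(\theta)=\exp_x\theta E_i$, let $\xi_i(\theta)$ be the parallel transport of $\xi$ along $\gamma_i$, and put
$$c_i(\theta)=\exp_{\gamma_i(\theta)}\big(h\,\xi_i(\theta)\big).$$
Then $\Phi_h(\gamma_i(\theta),t)=\int\Phi(c_i(\theta),t+h\tau)\,\mathrm d\nu$. The curves $c_i$ all start at $\exp_xh\xi$. Their initial velocities $\dot c_i$ have Gram matrix $I+o(1)$, and their covariant accelerations are $o(1)$.

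Since $\Phi$ is Lipschitz and semiconvex, the symmetric second difference quotients of $\theta\mapsto\Phi(c_i(\theta),t+h\tau)$ at $0$ are uniformly bounded below. By (F2), they converge for $\nu$-almost every $(\xi,\tau)$. Fatou's lemma gives
$$\Delta_P\Phi_h(x,t)\ \ge\ \int\sum_{i=1}^d\nabla^2\Phi(\dot c_i,\dot c_i)\,\mathrm d\nu-o(1).$$

Choose $C_2$ such that $B=\nabla^2\Phi+C_2I$ is positive semidefinite almost everywhere, and let $P'$ be the span of the $\dot c_i$. Then
$$\sum_iB(\dot c_i,\dot c_i)\ \ge\ (1-o(1))\operatorname{tr}_{P'}B\ \ge\ (1-o(1))(\partial_t\Phi+dC_2),$$
by (17). As $\partial_t\Phi$ is bounded, $\sum_i\nabla^2\Phi(\dot c_i,\dot c_i)\ge\partial_t\Phi-o(1)$. Integrating, we get
$$\Delta_P\Phi_h\ \ge\ \partial_t\Phi_h-o(1).$$

Finally, put $\phi=\Phi_h-\frac a3\big(1+\frac tT\big)$. For $h$ small enough, $\phi$ satisfies (9), is negative on $Z\times\{0\}$, and is positive on $X\times\{T\}$. ∎

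### Proof of Lemma 4

*Step 1: one trap.* Let $A$ be the trap of a barrier $\phi$. By Sard's theorem, $\phi$ has arbitrarily small regular values $c>0$. For $c$ small, $\phi$ is defined and satisfies (9) on $X\times[-c,T]$, and $\phi(\cdot,T)>c$. The open sets
$$O_c=\{(x,t):-c<t<T,\ \phi(x,t)<c\}$$
form a basis of neighbourhoods of $A$ in $X\times\mathbb R$. By (F4), it suffices to show that $O_c$ has no cohomology in degrees $\ge d$.

For $\eta>0$, define on $O_c$
$$G=-\frac t\eta-\log(c-\phi)-\log(t+c).$$
The closure of $O_c$ does not meet $\{t=T\}$, so $G$ is proper and bounded below. At a critical point of $G$,
$$\nabla_x\phi=0,\qquad\frac{\phi_t}{c-\phi}=\frac1\eta+\frac1{t+c}>\frac1\eta .$$
Thus $\phi_t>0$ and $0<c-\phi<\eta\max|\phi_t|$. Since $c$ is a regular value, there is $c_0>0$ such that, for all small $\eta$, we have $\phi_t\ge c_0$ at every critical point.

At such a point, (9) shows that the $d$ smallest eigenvalues of $\nabla_x^2\phi$ have sum greater than $c_0$. Hence $\nabla_x^2\phi\ge c_0/d$ on a subspace $N\subset T_xX$ of dimension $n-d+1$. The Hessians in $(x,t)$ satisfy
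$$(c-\phi)\operatorname{Hess}G\ \ge\ \operatorname{Hess}\phi+\frac{\phi_t^2}{c-\phi}\,\mathrm dt^2\ \ge\ \operatorname{Hess}\phi+\frac{c_0}{\eta}\,\mathrm dt^2 .$$
The form $\operatorname{Hess}\phi$ is bounded independently of $\eta$. So, for $\eta$ small enough, $\operatorname{Hess}G$ is positive definite on $N\oplus\mathbb R\partial_t$ at every critical point. It therefore has at least $n-d+2$ positive eigenvalues.

This property of $G$ is open in the strong $C^2$ topology. By (F3), we may replace $G$ by a Morse function which has the same property and is still proper and bounded below. Its indices are at most $(n+1)-(n-d+2)=d-1$, and (F3) gives the claim.

*Step 2: several traps.* Let $\phi_1,\dots,\phi_p$ be barriers with final times $T_1,\dots,T_p$, and let $T=\min T_i$. For $L>0$, put
$$\phi^{(L)}=\frac1L\log\Big(\frac1p\sum_{i=1}^pe^{L\phi_i}\Big),\qquad\pi_i=\frac{e^{L\phi_i}}{\sum_je^{L\phi_j}} .$$
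By convexity, on $X\times[0,T]$,
$$\Delta_P\phi^{(L)}\ \ge\ \sum_i\pi_i\,\Delta_P\phi_i\ >\ \sum_i\pi_i\,\partial_t\phi_i=\partial_t\phi^{(L)}.$$
As $L\to\infty$, $\phi^{(L)}$ increases uniformly to $\max_i\phi_i$, which is positive at time $T$. So $\phi^{(L)}$ is a barrier for large $L$. Its trap decreases to the intersection of the traps of the $\phi_i$. The result follows from Step 1 and (F4). ∎

### Proof of Theorem 5

Suppose that none of the sets $g(f^{-1}(z))$ is wide. For each $z\in Y$, Proposition 3 gives a barrier $\phi_z$ which is negative on $g(f^{-1}(z))\times\{0\}$. As $W$ is compact, the set
$$U_z=Y\setminus f\big(\{\omega\in W:\phi_z(g(\omega),0)\ge0\}\big)$$
is an open neighbourhood of $z$. Choose a finite subcover $U_1,\dots,U_p$ of $Y$, and let $A_1,\dots,A_p$ be the traps of the corresponding barriers. Define
$$A=\big\{(x,t,z)\in X\times\mathbb R\times Y:\ (x,t)\in A_i\text{ for every }i\text{ with }z\in U_i\big\}.$$

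The set $A$ is closed, because the $U_i$ are open. It lies in $(A_1\cup\dots\cup A_p)\times Y$, so it is compact. Each fibre of the projection $A\to Y$ is the intersection of a finite nonempty family of traps. By Lemma 4 and (F5),
$$\check H^j(A)=0\qquad\text{for all }j\ge d+\dim Y.$$

By the definition of the $U_i$, the map $\omega\mapsto(g(\omega),0,f(\omega))$ sends $W$ into $A$. Its composition with the projection $A\to X$ is $g$. Hence $g^*$ factors through $\check H^j(A)$ and vanishes for all $j\ge d+\dim Y$. This contradicts the hypothesis. ∎
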